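\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{On the Hausdorff dimension of symplectic boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U\subset\R^{2n}$ be bounded and open. We minimize the Hausdorff dimension of the boundary over all bounded open subsets of $\R^{2n}$ symplectomorphic to $U$. We prove that the minimum is either $2n-1$ or $2n$, and that in the second case all of these boundaries have positive Lebesgue measure. We then show that the second case occurs for star-shaped open sets in $\R^4$. In fact, every star-shaped open set in $\R^4$ contains another one of arbitrarily small volume with exactly the same ECH capacities. In particular, the volume property of ECH capacities fails for bounded open sets diffeomorphic to a ball.
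\end{abstract}
\maketitle

\section{Introduction}

Give $\R^{2n}$ the symplectic form $\omega=\sum dx_i\wedge dy_i$, and let $U\subset\R^{2n}$ be a non-empty open set. By a \emph{model} of $U$ we mean a bounded open subset of $\R^{2n}$ which is symplectomorphic to $U$. A symplectomorphism between two models need not extend to their closures, so their boundaries can be very different. The problem of deciding what an open symplectic manifold knows about its boundary goes back to Eliashberg--Gromov \cite{EG91} and Eliashberg--Hofer \cite{EH92}.

If one keeps only the volume form, there is no such knowledge. By Greene--Shiohama \cite{GS79}, a bounded open set diffeomorphic to a ball is carried onto a round ball by a volume-preserving diffeomorphism. The symplectic form, on the other hand, can force the boundary to be rough:

\begin{theorem}[Cristofaro-Gardiner--Hind \cite{CGH23}]\label{thm:CGH}
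For every $d<4$ there is a bounded open set $U\subset\R^4$, diffeomorphic to a ball, such that the boundary of every model of $U$ has inner Minkowski dimension at least $d$.
\end{theorem}

Edtmair \cite{Edt25} later found a star-shaped domain in $\R^4$, with boundary of class $C^{1,\alpha}$ for all $\alpha<1$, whose interior has no model with smooth boundary. Neither result forces the \emph{Hausdorff} dimension of the boundary to exceed $3$; recall that even a countable compact set can have full Minkowski dimension. In the other direction, Bro\'ci\'c--Matijevi\'c \cite{BM25} showed that the Hausdorff dimension can be raised at will: an open ellipsoid has models whose boundaries have any prescribed Hausdorff dimension in $(2n-1,2n]$. This leaves the following question.

\begin{center}
\fbox{\parbox{0.82\textwidth}{\begin{center}\textbf{Main Question:}\\
How far can the Hausdorff dimension of $\partial U$ be lowered by changing the model? Can one always make the boundary a Lebesgue null set?
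\end{center}}}
\end{center}

For bounded $U$, put
$$d(U):=\inf\{\dim_H\partial V \mid V \text{ is a model of } U\}.$$
The projection of $\partial V$ to a hyperplane contains the projection of $V$, which is open. So $\partial V$ has positive $(2n-1)$-dimensional measure, and $2n-1\le d(U)\le 2n$. In view of Theorem \ref{thm:CGH}, one might expect intermediate values to occur. They do not.

\begin{theorem}\label{thm:main}
Every non-empty bounded open set $U\subset\R^{2n}$ satisfies exactly one of the following:
\begin{enumerate}
\item Some model of $U$ has boundary of Hausdorff dimension $2n-1$.
\item Every model of $U$ has boundary of positive Lebesgue measure.
\end{enumerate}
In particular, $d(U)\in\{2n-1,2n\}$. For $2n=4$, both alternatives occur among star-shaped open sets.
\end{theorem}

The proof has a constructive half, which gives the dichotomy, and an obstructive half, which shows that the second alternative occurs. We describe them in turn.

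\subsection{Lowering the dimension}

A \emph{gauge} is a continuous increasing function $h\colon[0,\infty)\to[0,\infty)$ with $h(0)=0$. We write $\cH^h$ for the associated Hausdorff measure, and $N_t(A)$ for the open $t$-neighborhood of a set $A$.

\begin{theorem}\label{thm:construct}
Let $A\subset\R^{2n}$ be a compact Lebesgue null set, let $h$ be a gauge with $h(r)/r^{2n-1}\to0$ as $r\to0$, and let $\epsilon>0$. Then there is a homeomorphism $\Phi$ of $\R^{2n}$ such that:
\begin{itemize}
\item $\Phi$ is a uniform limit of Hamiltonian diffeomorphisms supported in $N_\epsilon(A)$, and moves each point by less than $\epsilon$;
\item $\Phi$ restricts to a smooth symplectomorphism $\R^{2n}\setminus A\to\R^{2n}\setminus\Phi(A)$;
\item $\cH^h(\Phi(A))=0$.
\end{itemize}
\end{theorem}

The projection argument above shows that the statement fails for $h(r)=r^{2n-1}$. To deduce the dichotomy in Theorem \ref{thm:main}, suppose that some model $V$ has null boundary. Apply Theorem \ref{thm:construct} to $A=\partial V$ and a gauge equal to $r^{2n-1}/\log(1/r)$ for small $r>0$. Then $\Phi(V)$ is a model, and its boundary $\Phi(\partial V)$ has Hausdorff dimension $2n-1$.

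The tool behind Theorem \ref{thm:construct} is Katok's method \cite{Kat73} of rearranging small cubes by a Hamiltonian diffeomorphism. As in the quantitative version of Sackel--Song--Varolgunes--Zhu \cite[Section 5]{SSVZ24}, the cubes are separated by thin walls, which take up all of the distortion. We use that the walls are negligible for $\cH^h$, and that the cubes meeting a null set can be collected in one small place.

\subsection{Boundaries of positive measure}

An open set $\Omega$ is \emph{star-shaped} if $0\in\Omega$ and $t\Omega\subset\Omega$ for all $t\in[0,1]$. Such a set is diffeomorphic to a ball. Let $c_k$ denote the $k$-th ECH capacity of Hutchings \cite{Hut11}. For a compact star-shaped domain $X\subset\R^4$ with smooth boundary, the \emph{volume property} says that $c_k(X)^2/4k\to\Vol(X)$ as $k\to\infty$ \cite{Hut11,CGHR15}. Theorem \ref{thm:CGH} is proved by studying the speed of this convergence for rougher sets. We show that for open sets the limit itself can be wrong.

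\begin{theorem}\label{thm:obstruct}
Let $\Omega\subset\R^4$ be a star-shaped open set, possibly unbounded, and let $\epsilon>0$. Then there is a star-shaped open set $U\subset\Omega$ such that
$$\Vol(U)<\epsilon\qquad\text{and}\qquad c_k(U)=c_k(\Omega)\quad\text{for all }k.$$
Every model $V$ of $U$ satisfies $\Vol(\overline V)\ge\Vol(\Omega)$.
\end{theorem}

Taking $\Omega$ to be a ball completes the proof of Theorem \ref{thm:main}. In this case the bound is sharp, because $U$ is one of its own models: the least possible measure of the boundary of a model is exactly $\Vol(\Omega)-\Vol(U)$. Taking $\Omega$ to be a cylinder gives:

\begin{corollary}
The cylinder $\{x_1^2+y_1^2<1\}\subset\R^4$ contains star-shaped open sets of arbitrarily small volume which do not embed symplectically into any ball in $\R^4$.
\end{corollary}

When $\Omega$ is a ball, the set $U$ of Theorem \ref{thm:obstruct} is necessarily dense in $\Omega$. The same rigidity can occur when the boundary is smooth away from a totally disconnected set.

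\begin{theorem}\label{thm:cantor}
There are a bounded open set $U\subset\R^4$, diffeomorphic to a ball, and a Cantor set $C\subset\partial U$ with the following properties. Near each point of $\partial U\setminus C$, the set $U$ is one side of a smooth hypersurface. Every model of $U$ has boundary of positive Lebesgue measure.
\end{theorem}

Both theorems rest on removing most of the volume of a star-shaped domain without creating short closed Reeb orbits. This idea is due to Abbondandolo--Bramham--Hryniewicz--Salom\~ao \cite{ABHS18,ABHS19}, who used it to produce contact forms of large systolic ratio. We prove the version that we need, in which the domain shrinks through a continuous family. Spectrality then keeps the first $K$ capacities constant, by the argument used in Irie's closing lemma \cite{Iri15}. Finally, we take the union of the resulting thin domains over all $K$.

\begin{remark}
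Cristofaro-Gardiner and Hind prove Theorem \ref{thm:CGH} for relatively compact images in an arbitrary symplectic $4$-manifold. Our obstruction uses the finiteness of the ECH capacities of the target; see Remark \ref{rem:target} and Section \ref{ssec:target}.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the facts that we use about ECH capacities and Hausdorff content. Theorems \ref{thm:obstruct} and \ref{thm:cantor} are proved in Section \ref{sec:obstruct}. Theorem \ref{thm:construct} is proved in Section \ref{sec:construct}, which can be read independently. Section \ref{sec:questions} contains some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Star-shaped domains}

Let $\lambda=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$. A \emph{smooth star-shaped domain} is a compact domain $X\subset\R^4$ which is star-shaped about the origin and whose boundary $Y$ is smooth and transverse to the radial vector field. Then $\alpha=\lambda|_Y$ is a contact form. For a smooth function $f\colon Y\to[1,\infty)$, the set
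$$X_f:=\{\sqrt\tau\,y\mid y\in Y,\ 0\le\tau\le 1/f(y)\}\subset X$$
is again a smooth star-shaped domain. Radial projection identifies its boundary with $(Y,\alpha/f)$, and by Stokes' theorem
\begin{equation}\label{eq:vol}
\Vol(X_f)=\frac12\int_Y f^{-2}\,\alpha\wedge d\alpha.
\end{equation}
For a $C^\infty$-generic $f>1$, the form $\alpha/f$ is nondegenerate. A nondegenerate contact form has finitely many closed Reeb orbits below any given period.

Every compact subset of a star-shaped open set $\Omega$ lies in the interior of a smooth star-shaped domain $X\subset\Omega$. Indeed, the radial function of $\Omega$ is positive and lower semicontinuous, so it is the supremum of a strictly increasing sequence of positive smooth functions.

\subsection{ECH capacities}

Hutchings \cite{Hut11} associates to each compact $4$-dimensional Liouville domain $X$, possibly disconnected, a sequence $0=c_0(X)\le c_1(X)\le\cdots\le\infty$. These numbers are finite for smooth star-shaped domains. They have the following properties.

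\begin{itemize}
\item \textbf{Monotonicity.} If $X$ embeds symplectically into $\inte X'$, then $c_k(X)\le c_k(X')$.
\item \textbf{Conformality.} Multiplying the symplectic form by $r>0$ multiplies $c_k$ by $r$.
\item \textbf{Disjoint union.} $c_k(X\sqcup X')=\max_{i+j=k}\big(c_i(X)+c_j(X')\big)$.
\item \textbf{Spectrality.} If $X$ is a smooth star-shaped domain, then $c_k(X)$ is a finite, possibly empty, sum of periods of closed Reeb orbits on $\partial X$.
\item \textbf{Volume.} If all $c_k(X)$ are finite, then $c_k(X)^2/4k\to\Vol(X)$ as $k\to\infty$.
\end{itemize}

The first three are proved in \cite{Hut11}. Spectrality holds by definition if the contact form is nondegenerate, and by \cite[Lemma 2.4]{Iri15} in general. The volume property is \cite[Theorem 1.1]{CGHR15}. Outside Remark \ref{rem:target} we use it only for finite disjoint unions of balls, for which it is already in \cite[Section 8]{Hut11}.

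By monotonicity and conformality, $c_k(X_f)\le c_k(X)$, and $c_k(X_f)$ is continuous in $f$ for the $C^0$ topology.

For an open set $U\subset\R^4$, one defines $c_k(U)$ to be the supremum of $c_k(X)$ over all Liouville domains $X$ that embed symplectically into $U$ \cite[Definition 4.9]{Hut11}. This is a symplectic invariant of $U$ and is monotone under inclusion. For a smooth star-shaped domain we have $c_k(\inte X)=c_k(X)$. For a star-shaped open set $\Omega$, the number $c_k(\Omega)$ is the supremum of $c_k(X)$ over smooth star-shaped domains $X\subset\Omega$.

\subsection{Hausdorff content}

For a gauge $h$, let $\cH^h_\infty(E)$ be the infimum of $\sum_i h(\diam E_i)$ over all countable covers of $E$ by bounded open sets $E_i$. This quantity is monotone and subadditive, and it vanishes if and only if $\cH^h(E)=0$. Directly from the definition, if $\cH^h_\infty(E)<\delta$, then the same holds for some open neighborhood of $E$.

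\section{An obstruction to boundaries of measure zero}\label{sec:obstruct}

\subsection{The volume of the closure}

The following estimate comes from filling the complement of a set by balls, as in \cite[Section 8]{Hut11}.

\begin{proposition}\label{prop:weyl}
Let $V\subset\R^4$ be a non-empty open set. Then
$$\liminf_{k\to\infty}\frac{c_k(V)^2}{4k}\ge\Vol(V).$$
If $V$ is bounded, then also
$$\limsup_{k\to\infty}\frac{c_k(V)^2}{4k}\le\Vol(\overline V).$$
\end{proposition}

\begin{proof}
By Vitali's covering theorem, the volume of an open set is the supremum of the volumes of the finite disjoint unions of closed round balls that it contains. The first inequality therefore follows from the volume property.

For the second, choose a closed ball $B$ with $\overline V\subset\inte B$. Let $P$ be a non-empty finite disjoint union of closed round balls in $\inte B\setminus\overline V$, and put $b=\Vol(B)$ and $p=\Vol(P)$. If a Liouville domain $X$ embeds into $V$, then $X\sqcup P$ embeds into $\inte B$. Hence
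$$c_k(V)\le c_{k+l}(B)-c_l(P)\qquad\text{for all }k,l.$$
Take $l=\lfloor kp/(b-p)\rfloor$. By the volume property for $B$ and for $P$,
$$\limsup_{k\to\infty}\frac{c_k(V)}{2\sqrt k}\le\frac{b}{\sqrt{b-p}}-\frac{p}{\sqrt{b-p}}=\sqrt{b-p}.$$
Now let $p$ tend to $b-\Vol(\overline V)$.
\end{proof}

\begin{remark}\label{rem:target}
The same proof works if $B$ is replaced by any Liouville domain whose ECH capacities are all finite, and the round balls by Darboux balls. So the lower bounds on $\Vol(\overline V)$ proved below also hold for relatively compact symplectic images $V$ in the interior of such a domain.
\end{remark}

\subsection{Long tubes}

Let $(Y,\alpha)$ be a closed contact $3$-manifold with Reeb flow $\varphi_t$, and let $\mu$ be the measure defined by $\alpha\wedge d\alpha$. Write $D(A)\subset\R^2$ for the closed disk of area $A$ centered at the origin, and $\lambda_0=\frac12(x\,dy-y\,dx)$. A \emph{tube of length $T$} is the image of an embedding
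$$\iota\colon[0,T]\times D(A)\to Y\qquad\text{with}\qquad\iota^*\alpha=dt+\lambda_0.$$
Its measure is $TA$, and the Reeb vector field in it is $\partial_t$. We need to cover a fraction of $Y$ by tubes of length $T$, with the fraction independent of $T$.

\begin{lemma}\label{lem:tubes}
Suppose that $\alpha$ is nondegenerate, and let $T\ge2$. Then there are finitely many pairwise disjoint tubes of length $T$ whose total measure exceeds $\mu(Y)/10$.
\end{lemma}

\begin{proof}
Choose a compact set $Y_0\subset Y$ with $\mu(Y_0)>\frac34\mu(Y)$ which misses the finitely many closed orbits of period at most $T+2$. By the Darboux theorem for contact forms, each point of $Y_0$ is the center of a small open transverse disk $S$, with coordinates in which $\alpha|_S=\lambda_0$. If $S$ is small enough, then $(t,z)\mapsto\varphi_t(z)$ is an embedding of $[-1,T+1]\times S$. It pulls $\alpha$ back to $dt+\lambda_0$. Choose such disks $S_1,\dots,S_m$ so that the open sets $\varphi_{(-1,1)}(S_i)$ cover $Y_0$.

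Let $v$ be the supremum of $\mu(F)$ over all finite disjoint unions $F$ of tubes of length $T$. Suppose for a contradiction that $v\le\mu(Y)/10$. Choose such an $F$ with
\begin{equation}\label{eq:nearsup}
\mu(F)>v-\frac{\mu(Y)}{8m},
\end{equation}
and let $F'=\varphi_{[-T-2,T+2]}(F)$. Each tube of $F$ sweeps out a set of at most $(3T+4)/T\le5$ times its own measure. Thus $\mu(F')\le5v\le\mu(Y)/2$, and $\mu(Y_0\setminus F')>\mu(Y)/4$.

Consider the open subsets
$$S_i':=\{z\in S_i\mid \varphi_{[-1,T+1]}(z)\cap F=\emptyset\}.$$
If $z\in S_i$, $|t|<1$ and $\varphi_t(z)\notin F'$, then $z\in S_i'$. So the sets $\varphi_{(-1,1)}(S_i')$ cover $Y_0\setminus F'$. It follows that some $S_i'$ has area at least $\mu(Y)/8m$.

For $c\in S_i'$, let $\lambda_c$ be the translate of $\lambda_0$ centered at $c$. Then $\lambda_0=\lambda_c+d\ell_c$ for an affine function $\ell_c$ with $\ell_c(c)=0$. By Vitali's theorem, we can cover at least half of the area of $S_i'$ by finitely many disjoint closed disks $c+D(A_c)\subset S_i'$, each so small that $|\ell_c|\le1$ on it. The map
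$$[0,T]\times D(A_c)\to Y,\qquad(t,z)\mapsto\varphi_{t-\ell_c(c+z)}(c+z),$$
pulls $\alpha$ back to $dt+\lambda_0$. Its image is a tube contained in $\varphi_{[-1,T+1]}(c+D(A_c))$. These tubes are disjoint from $F$ and from each other, and their total measure is at least
$$T\cdot\frac12\cdot\frac{\mu(Y)}{8m}\ge\frac{\mu(Y)}{8m}.$$
By \eqref{eq:nearsup}, adding them to $F$ contradicts the definition of $v$.
\end{proof}

\subsection{Removing volume}

\begin{lemma}\label{lem:step}
Let $X$ be a smooth star-shaped domain whose boundary contact form is nondegenerate, and let $K\ge1$. Then there is a smooth star-shaped domain $X'\subset X$ such that
$$\Vol(X')\le\tfrac{59}{60}\Vol(X)\qquad\text{and}\qquad c_k(X')=c_k(X)\quad\text{for all }k\le K.$$
\end{lemma}

\begin{proof}
Fix smooth functions $\beta,g\colon[0,1]\to[0,1]$ such that:
\begin{itemize}
\item $\beta=1$ on $[\frac14,\frac34]$, and $\beta=0$ near $0$ and near $1$;
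\item $g$ is non-increasing, $g=1$ on $[0,\frac12]$, and $g=0$ near $1$.
\end{itemize}
Put $C_0=2+\max|g'|$ and $L=c_K(X)$, and choose $T>\max(2,C_0L)$. Apply Lemma \ref{lem:tubes} to $(Y,\alpha)=(\partial X,\lambda|_{\partial X})$ and this $T$.

On a tube $[0,T]\times D(A)$, use the coordinate $a=\pi(x^2+y^2)$ and the polar angle $\theta\in\R/\Z$, so that $\alpha=dt+a\,d\theta$. For $s\in[0,1]$, define $f_s\colon Y\to[1,2]$ by
$$f_s=1+s\,\beta(t/T)\,g(a/A)$$
on each tube, and by $f_s=1$ elsewhere. This function is smooth, and $f_s-1$ is supported in the interiors of the tubes.

\textbf{Claim}: Every closed Reeb orbit of $\alpha/f_s$ of period at most $L$ is a closed Reeb orbit of $\alpha$, with the same period.

Write $f=f_s$. The Reeb vector field $R$ of $\alpha/f$ is the contact vector field with $\alpha(R)=f$. In a tube it is determined by this equation together with $\iota_Rd\alpha=(\partial_tf)\,\alpha-df$, which gives
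$$R=(f-a\,\partial_af)\,\partial_t+a\,(\partial_tf)\,\partial_a+(\partial_af)\,\partial_\theta.$$
Hence, with $u=a/A$,
$$dt(R)=1+s\,\beta(t/T)\big(g(u)-ug'(u)\big)\in[1,C_0].$$
Near the side $[0,T]\times\partial D(A)$ we have $R=\partial_t$, so no orbit enters or leaves the tube through its side. An orbit that meets the interior of the tube must therefore run through it from $t=0$ to $t=T$, with $t$ strictly increasing. This takes time at least $T/C_0>L$. So a closed orbit of period at most $L$ avoids the interiors of all the tubes. Then $f=1$ in a neighborhood of the orbit, and the claim follows.

Let $\Lambda$ be the set of finite sums of periods of closed Reeb orbits of $\alpha$ which lie in $[0,L]$. Since $\alpha$ is nondegenerate, $\Lambda$ is finite. For $k\le K$ we have $c_k(X_{f_s})\le c_k(X)\le L$. By spectrality and the claim, $c_k(X_{f_s})\in\Lambda$. As $s\mapsto c_k(X_{f_s})$ is continuous, it is constant. Thus $X':=X_{f_1}$ satisfies $c_k(X')=c_k(X)$ for all $k\le K$.

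Finally, $f_1=2$ on at least a quarter of the measure of each tube. By \eqref{eq:vol},
$$\Vol(X)-\Vol(X')\ge\frac34\cdot\frac14\cdot\frac1{10}\Vol(X)>\frac1{60}\Vol(X).\qedhere$$
\end{proof}

The factor $\frac{59}{60}$ depends on neither $X$ nor $K$, so we can iterate.

\begin{proposition}\label{prop:thin}
Let $X$ be a smooth star-shaped domain, let $K\ge1$ and let $\delta>0$. Then there is a smooth star-shaped domain $X'\subset\inte X$ such that
$$\Vol(X')<\delta\qquad\text{and}\qquad c_k(X')\ge c_k(X)-\delta\quad\text{for all }k\le K.$$
\end{proposition}

\begin{proof}
Choose $N\ge1$ with $(59/60)^N\Vol(X)<\delta$, and carry out the following two steps $N$ times. First, replace the current domain by a smooth star-shaped domain in its interior with nondegenerate boundary, so close to it that each of $c_1,\dots,c_K$ drops by at most $\delta/N$. Second, apply Lemma \ref{lem:step}.
\end{proof}

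\begin{proof}[Proof of Theorem \ref{thm:obstruct}]
Choose smooth star-shaped domains $X_1\subset X_2\subset\cdots\subset\Omega$ whose interiors exhaust $\Omega$. Then $c_k(X_j)\to c_k(\Omega)$ as $j\to\infty$, for each $k$. Proposition \ref{prop:thin} gives smooth star-shaped domains $X_j'\subset X_j$ with
$$\Vol(X_j')<2^{-j}\epsilon\qquad\text{and}\qquad c_k(X_j')\ge c_k(X_j)-\tfrac1j\quad\text{for all }k\le j.$$
Define
$$U:=\bigcup_{j\ge1}\inte X_j'.$$
This is a star-shaped open subset of $\Omega$ with $\Vol(U)<\epsilon$. For fixed $k$ and all $j\ge k$,
$$c_k(X_j)-\tfrac1j\le c_k(X_j')\le c_k(U)\le c_k(\Omega).$$
Letting $j\to\infty$ shows that $c_k(U)=c_k(\Omega)$.

If $V$ is a model of $U$, then $c_k(V)=c_k(\Omega)$ for all $k$. Applying Proposition \ref{prop:weyl} to $V$ and to $\Omega$ gives
$$\Vol(\overline V)\ge\limsup_{k\to\infty}\frac{c_k(\Omega)^2}{4k}\ge\Vol(\Omega).\qedhere$$
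\end{proof}

\subsection{A boundary that is smooth outside a Cantor set}

We now make the thin domains disjoint. Each generation is placed in the room that the earlier ones have left free.

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
For $j\ge0$, we construct a finite family $\cB_j$ of pairwise disjoint closed round balls, with union $C_j$, and a smoothly embedded closed $4$-ball $W_j\subset\R^4$. They will satisfy:
\begin{enumerate}
\item[(a)] $\Vol(W_j)<\frac18$ and $\Vol(C_j\setminus W_j)>\frac14$.
\item[(b)] The interior of each ball of $\cB_j$ meets both $\inte W_j$ and $\R^4\setminus W_j$.
\end{enumerate}
For $j\ge1$ we require in addition:
\begin{enumerate}
\item[(c)] $C_j\subset\inte C_{j-1}\setminus W_{j-1}$. The balls of $\cB_j$ have diameter less than $2^{-j}$, and each ball of $\cB_{j-1}$ contains at least two of them.
\item[(d)] $W_{j-1}\subset W_j$ and $W_j\setminus C_{j-1}=W_{j-1}\setminus C_{j-1}$.
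\item[(e)] $c_{k_j}(\inte W_j)^2\ge k_j$ for some $k_j\ge j$.
\end{enumerate}

Let $\cB_0$ consist of a single ball of volume $\frac12$, and let $W_0$ be a small concentric ball. Suppose that $\cB_{j-1}$ and $W_{j-1}$ are given. By (a), (b) and Vitali's theorem, we can choose $\cB_j$ satisfying (c) with $\Vol(C_j)>\frac14$. By the volume property, there is some $k_j\ge j$ with $c_{k_j}(C_j)^2>k_j$.

Apply Proposition \ref{prop:thin}, with $K=k_j$ and a small $\delta$, to each $B\in\cB_j$, taking its center as the origin. We obtain domains $P_B\subset\inte B$ of arbitrarily small total volume. If $\delta$ is small enough, the disjoint union property gives
\begin{equation}\label{eq:generation}
c_{k_j}\Big(\bigsqcup_{B\in\cB_j}P_B\Big)^2>k_j.
\end{equation}

For $B\in\cB_j$, let $\widehat B$ be the ball of $\cB_{j-1}$ that contains it. By (b), the component of $\inte\widehat B\setminus W_{j-1}$ containing $B$ has a boundary point on $\partial W_{j-1}\cap\inte\widehat B$. Removing finitely many disjoint smooth closed balls from this component leaves it connected. So we can join $\partial P_B$ to $\partial W_{j-1}$ by an arc in $\inte\widehat B$ which meets $W_{j-1}\cup\bigcup_{B'}P_{B'}$ only at its endpoints, and transversally there. By general position, we may take these arcs to be embedded and pairwise disjoint.

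Let $W_j$ be the union of $W_{j-1}$, the domains $P_B$, and thin $1$-handles along the arcs, with the corners filled in smoothly. It is a boundary connected sum of closed balls, and hence a closed ball. If $\delta$ and the handles are small enough, then (a), (b) and (d) hold. Property (e) follows from \eqref{eq:generation} by shrinking each $P_B$ slightly. This completes the induction.

Now define
$$U:=\bigcup_j\inte W_j\qquad\text{and}\qquad C:=\bigcap_jC_j.$$
Every compact subset of $U$ lies in a smoothly embedded closed ball in $U$. By the disk theorem \cite{Pal60}, $U$ is therefore diffeomorphic to $\R^4$. By (c), $C$ is a Cantor set disjoint from $U$, and by (b) it lies in $\partial U$. By (d), $U$ agrees with $\inte W_j$ outside $C_j$. So near each point of $\partial U\setminus C$, the set $U$ is one side of some $\partial W_j$.

Let $V$ be a model of $U$. By (e) and Proposition \ref{prop:weyl}, $\Vol(\overline V)\ge\frac14$. By (a), $\Vol(V)=\Vol(U)\le\frac18$. Hence $\Vol(\partial V)\ge\frac18$.
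\end{proof}

\section{Lowering the dimension of a null set}\label{sec:construct}

In this section $n\ge1$ is arbitrary, and $h$ is a gauge with $h(r)/r^{2n-1}\to0$ as $r\to0$. All cubes are closed and have sides parallel to the coordinate axes. For a cube $q$ and $0<\eta<1$, let $q^\eta$ be the concentric cube whose side is $1-\eta$ times that of $q$.

We begin with the form of Katok's lemma \cite{Kat73} that we need, and include its short proof.

\begin{lemma}\label{lem:katok}
Divide a cube $Q\subset\R^{2n}$ into $M^{2n}$ equal subcubes. Let $\sigma$ be a permutation of the subcubes and let $0<\eta<1$. Then there is a Hamiltonian diffeomorphism $\psi$, compactly supported in $\inte Q$, such that $\psi(q^\eta)=\sigma(q)^\eta$ for every subcube $q$.
\end{lemma}

\begin{proof}
The transpositions of two subcubes $q_1,q_2$ with a common facet generate all permutations, so it suffices to treat one such transposition. After translating and renumbering the complex coordinates, we have
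$$q_1\cup q_2=\Pi\times Q'\subset\C\times\C^{n-1},$$
where $\Pi$ is a rectangle centered at $0$ and $Q'$ is a cube. The map $(z_1,z')\mapsto(-z_1,z')$ exchanges $q_1^\eta$ and $q_2^\eta$. Let $E\subset\inte\Pi\setminus\{0\}$ be the projection of $q_1^\eta\cup q_2^\eta$ to $\C$.

Choose a smooth, convex, centrally symmetric compact domain $D\subset\inte\Pi$ with $E\subset\inte D$. Let $F\colon\C\to[0,\infty)$ be the function which is homogeneous of degree $2$ and equals $\area(D)$ on $\partial D$. The set $\{F\le u\}$ has area $u$, so each orbit of the Hamiltonian flow of $F$ on $\C\setminus\{0\}$ has period $1$. On each orbit, $-\mathrm{id}$ is an involution without fixed points which commutes with the flow. Hence $-\mathrm{id}$ is the time-$\frac12$ map.

Let $\chi$ be a smooth function with compact support in $(0,\area(D))$ such that $\chi(u)=u$ near $F(E)$. Let $\kappa$ be a smooth function with compact support in $\inte Q'$ which equals $1$ near $(Q')^\eta$; if $n=1$, take $\kappa=1$. The Hamiltonian
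$$H(z_1,z')=\tfrac12\,\chi(F(z_1))\,\kappa(z')$$
is smooth and compactly supported in $\inte(q_1\cup q_2)$. Its time-$1$ map is $(z_1,z')\mapsto(-z_1,z')$ on $q_1^\eta\cup q_2^\eta$.
\end{proof}

The lemma gives no control on $\psi$ in the walls between the cubes $q^\eta$. We will only need that $\psi$ maps the union of the walls to itself.

\begin{proposition}\label{prop:gather}
Let $A\subset\R^{2n}$ be a compact null set, let $O$ be an open neighborhood of $A$, and let $\delta>0$. Then there is a Hamiltonian diffeomorphism $\psi$, compactly supported in $O$, which moves each point by less than $\delta$ and satisfies $\cH^h_\infty(\psi(A))<\delta$.
\end{proposition}

\begin{proof}
Take a cubical grid of side $\ell$, so fine that its cubes have diameter less than $\delta$ and those meeting $A$ lie in $O$. Call the latter $Q_1,\dots,Q_m$. Choose $0<r<\ell$ with
$$m\,h(2\sqrt{2n}\,r)<\delta/2.$$

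Divide each $Q_i$ into $M^{2n}$ equal subcubes, and mark those which meet $A$. Since $A$ is compact and null, the total volume of the marked subcubes tends to $0$ as $M\to\infty$. So for large $M$, each $Q_i$ contains at most $\lfloor rM/\ell\rfloor^{2n}$ of them. Fix such an $M$. There is then a permutation $\sigma_i$ of the subcubes of $Q_i$ which takes all of the marked ones into a single cube $Q_i^*\subset Q_i$ of side at most $r$.

Let $S$ be the union of the boundaries of all the subcubes. It is covered by a constant times $\rho^{1-2n}$ balls of diameter $\rho$, for all small $\rho$. Our assumption on $h$ thus gives $\cH^h_\infty(S)=0$. So $S$ has an open neighborhood of content less than $\delta/2$. As $S$ is compact, for small $\eta$ this neighborhood contains the union of the walls,
$$W:=\bigcup_iQ_i\setminus\bigcup_qq^\eta,$$
where $q$ ranges over all of the subcubes. Thus $\cH^h_\infty(W)<\delta/2$.

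Apply Lemma \ref{lem:katok} in each $Q_i$, with $\sigma_i$ and this $\eta$, and let $\psi$ be the product of the resulting maps. It is compactly supported in $O$. It preserves each $Q_i$, so it moves each point by less than $\delta$. It also permutes the cubes $q^\eta$, so $\psi(W)=W$.

Every point of $A$ lies either in $W$ or in $q^\eta$ for a marked subcube $q$. Therefore
$$\psi(A)\subset W\cup Q_1^*\cup\dots\cup Q_m^*,$$
and $\cH^h_\infty(\psi(A))<\delta/2+m\,h(2\sqrt{2n}\,r)<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construct}]
Put $\Phi_0=\mathrm{id}$ and $O_1=N_\epsilon(A)$. Suppose that we have a compactly supported Hamiltonian diffeomorphism $\Phi_{j-1}$ and an open neighborhood $O_j$ of $\Phi_{j-1}(A)$. Choose $0<\delta_j<2^{-j}\epsilon$ so small that
\begin{equation}\label{eq:inverse}
|x-y|<\delta_j\quad\Longrightarrow\quad|\Phi_{j-1}^{-1}(x)-\Phi_{j-1}^{-1}(y)|<2^{-j}.
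\end{equation}
Apply Proposition \ref{prop:gather} to the compact null set $\Phi_{j-1}(A)$, with $O_j$ and $\delta_j$, to obtain $\psi_j$. Put $\Phi_j=\psi_j\circ\Phi_{j-1}$. Then $\Phi_j(A)$ is a compact subset of $O_j$ of content less than $\delta_j$. So it has an open neighborhood $O_{j+1}$ with
$$\overline{O_{j+1}}\subset O_j,\qquad O_{j+1}\subset\Phi_j(N_{1/j}(A)),\qquad\cH^h_\infty(O_{j+1})<\delta_j.$$
This completes the induction.

All of the $\Phi_j$ are supported in $N_\epsilon(A)$. They converge uniformly, since $\sum\delta_j<\epsilon$, and their inverses converge uniformly by \eqref{eq:inverse}. Hence the limit $\Phi$ is a homeomorphism, and it moves each point by less than $\epsilon$.

For $i>j$, the map $\psi_i$ is supported in $O_{j+1}\subset\Phi_j(N_{1/j}(A))$. So $\Phi=\Phi_j$ outside $N_{1/j}(A)$. As $j$ is arbitrary, $\Phi$ agrees with a symplectomorphism near every point outside $A$. It therefore restricts to a symplectomorphism $\R^{2n}\setminus A\to\R^{2n}\setminus\Phi(A)$.

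Finally, $\Phi_i(A)\subset O_{j+2}$ for all $i>j$, so $\Phi(A)\subset\overline{O_{j+2}}\subset O_{j+1}$. Thus $\cH^h_\infty(\Phi(A))<\delta_j$ for every $j$, and $\cH^h(\Phi(A))=0$.
\end{proof}

\section{Further questions}\label{sec:questions}

\subsection{Higher dimensions}

The dichotomy of Theorem \ref{thm:main} holds in every dimension. In $\R^2$, the second alternative is impossible for a set diffeomorphic to a disk, by \cite{GS79}. Our examples in $\R^4$ depend on the volume property of ECH capacities, and we have no substitute for it in higher dimensions.

\begin{question}
Let $n\ge3$. Does every bounded star-shaped open set in $\R^{2n}$ have a model whose boundary is a null set?
\end{question}

\subsection{The least volume of the closure}

For the sets of Theorem \ref{thm:obstruct} with $\Omega$ a ball, the bound in Proposition \ref{prop:weyl} is attained. This might be a general fact.

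\begin{question}
Let $U\subset\R^4$ be a bounded star-shaped open set. Is the infimum of $\Vol(\overline V)$ over all models $V$ of $U$ equal to $\limsup_k c_k(U)^2/4k$?
\end{question}

\subsection{Other targets}\label{ssec:target}

A thin domain from Proposition \ref{prop:thin} with $K$ large needs a great deal of room around it in $\R^4$, although its own volume is small. We do not know whether it needs this room in every symplectic $4$-manifold.

\begin{question}
Let $U$ be the set constructed in Theorem \ref{thm:obstruct}, with $\Omega$ a ball and $\epsilon<\Vol(\Omega)$. Does $U$ embed into some closed symplectic $4$-manifold as an open set whose boundary has measure zero?
\end{question}

\end{document}
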